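\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\makeatletter\let\c@equation\c@theorem\makeatother
\renewcommand{\theequation}{\thetheorem}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\vare}{\varepsilon}
\newcommand{\bp}{\noindent{\sc Proof: }}
\newcommand{\ep}{\hfill$\Box$\medskip\par}

\begin{document}
\title{And\^o's Theorem and Nehari's Theorem in $L^p$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A positive contraction on an $L^p$ space dilates to an isometry of an
$L^p$ space. We show that, for every $p\neq 2$, two commuting positive
contractions need not dilate to commuting isometries, although doubly
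substochastic ones always do. The same obstruction shows that Nehari's
theorem fails on $\ell^p$ for every $p \neq 2$: a bounded Hankel matrix
need not have a symbol that is an $\ell^p$ multiplier.
\end{abstract}

\setcounter{section}{-1}
\section{Introduction}

Our subject is the dilation theory of two commuting operators on an
$L^p$ space. Throughout, $1<p<\infty$ and $1/p+1/q=1$.

\begin{definition}\label{defdil}
Let $T_1,T_2$ be commuting contractions on a Banach space $X$. A
{\em dilation} of $(T_1,T_2)$ on a Banach space $Y$ consists of
commuting isometries $U_1,U_2$ on $Y$, and contractions $J:X\to Y$ and
$Q:Y\to X$, such that
\[
T_1^jT_2^k = Q\,U_1^jU_2^k\,J \qquad (j,k\geq 0).
\]
\end{definition}

Suppose $Y$ is an $L^p$ space and the isometries are invertible. Then
transference \cite{CW} gives the $L^p$ form of And\^o's inequality,
\begin{equation}\label{ando}
\|P(T_1,T_2)\| \ \leq\ \|P(S_1,S_2)\| .
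\end{equation}
Here $S_1,S_2$ are the coordinate shifts on $\ell^p(\Z^2)$, and $P$ is
any polynomial with scalar or matrix coefficients.

Which pairs have such a dilation?

When $p=2$ they all do, by T.~And\^o's theorem \cite{An}. When $p\neq2$
a hypothesis is needed even for one operator, since S.~Drury \cite{Dr}
found a contraction on $\ell^4$ that violates the one variable case of
(\ref{ando}). The standard hypothesis is positivity. M.~Akcoglu and
L.~Sucheston \cite{AS} proved that a positive contraction on $L^p$
dilates to an invertible isometry of an $L^p$ space; for the resulting
inequality see \cite{CRW,Pe}.

Whether this extends to two commuting positive contractions has, as far
as we know, remained open, and there are several partial results.
S.~Fackler and J.~Gl\"uck \cite{FG} dilate any family of positive
contractions simultaneously, but their isometries need not commute.
Under Ritt type hypotheses, commuting dilations in which $J$ and $Q$ are
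merely bounded are obtained in \cite{MR,AL}. S.~K.~Ray \cite{Ra} found
further classes of tuples that dilate, and showed that the analogue of
(\ref{ando}) fails for sufficiently many commuting contractions.

Parts of our argument parallel the construction that J.~Agler and
J.~E.~McCarthy \cite{AM} used to put And\^o's inequality on a
distinguished variety. They observe that commutativity makes two Gram
matrices equal. A unitary therefore carries one system of vectors to the
other. The transfer function of this lurking unitary is inner, and it
yields the dilation.

For doubly substochastic operators, the equality of Gram matrices can be
replaced by an equality of measures. The lurking unitary is then a
measure preserving map, and And\^o's theorem holds for every $p$
(Theorem~\ref{thmpos}).

For general positive contractions, a dilation still forces the lurking
isometry to exist. But Gram matrices in $L^p$ are not symmetric, and
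commutativity controls only half of their entries. This gives our first
main result, Theorem~\ref{thmneg}: for every $p\neq 2$ there are two
commuting positive contractions on four dimensional $\ell^p$ that have
no dilation on any $L^p$ space, or indeed on any strictly convex space.
In Section~\ref{secineq} we show that (\ref{ando}) itself fails for
positive pairs. It fails with $2$-by-$2$ matrix coefficients for every
$p\neq2$, and with scalar coefficients for all $p\neq 2$ near $2$. We do
not settle the scalar inequality for the other values of $p$.

We also consider a second problem, about
Hankel operators. Let $M_p$ be the space of sequences $m=(m_k)_{k\in\Z}$
for which convolution by $m$ is bounded on $\ell^p(\Z)$, with the
operator norm. For a sequence $h=(h_k)_{k\geq1}$, let
\[
H(h) = (h_{i+j+1})_{i,j\geq 0}.
\]
Call $m$ a {\em symbol} for $H(h)$ if $m_k=h_k$ for all $k\geq1$. If
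there is a symbol in $M_p$, then $H(h)$ is a corner of a bounded
convolution operator, so it is bounded on $\ell^p$. For $p=2$ the
converse is Z.~Nehari's theorem \cite{Ne}, the basic case of commutant
lifting. For other $p$, the converse is posed as an open problem by
A.~B\"ottcher and B.~Silbermann \cite[Ch.~2]{BS}, and we know of no
earlier solution.

Our second main result, Theorem~\ref{thmneh}, is that the converse is
false for every $p\neq2$. For example, let $h_{2^l}=1/(l+1)$ for
$l\ge 0$, and let $h_k=0$ otherwise. Then $H(h)$ is compact on every
$\ell^p$, but it has a symbol in $M_p$ only when $p=2$. The proof uses a
transfer function that satisfies half of the equations of an inner
function.

We write $\la x,y\ra=\sum x_iy_i$ for the bilinear pairing of $\ell^p$
with $\ell^q$. For a real number $x$ we put
$x^\sharp=|x|^{p-1}\,{\rm sgn}\,x$, and we apply $\sharp$ to real
vectors entry by entry. Thus
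$\la x,x^\sharp\ra=\|x\|_p^p=\|x^\sharp\|_q^q$.

\section{Doubly substochastic pairs}

Let $\mu$ be a finite measure on a standard Borel space $\Omega$. A
positive operator $T$ is {\em doubly substochastic} if it is a
contraction on both $L^1(\mu)$ and $L^\infty(\mu)$. It is then a
contraction on $L^p(\mu)$, and it is given by a kernel:
\[
Tf(s)=\int f(s')\,K(s,ds'),\qquad K(s,\Omega)\leq1,\qquad \mu K\leq\mu ,
\]
where $(\mu K)(E)=\int K(s,E)\,d\mu(s)$.

The function $1-T1$ and the measure $\mu-\mu K$ will play the part of
the defect operators. Adjoin two points $\circ$ and $\dagger$ to
$\Omega$, call the result $\hat\Omega$, and let
$\hat\mu=\mu+\delta_\circ+\delta_\dagger$. Extend $K$ by
\begin{align*}
\hat K(s,\cdot)&=K(s,\cdot)+(1-K(s,\Omega))\,\delta_\dagger
\qquad(s\in\Omega),\\
\hat K(\dagger,\cdot)&=\delta_\dagger,\\
\hat K(\circ,\cdot)&=\delta_\circ+(\mu-\mu K).
\end{align*}
The extension has two properties.

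\medskip\noindent
(a) If $s\neq\circ$, then $\hat K(s,\cdot)$ is a probability measure on
$\Omega\cup\{\dagger\}$.

\noindent
(b) The restriction of $(\mu+\delta_\circ)\hat K$ to
$\Omega\cup\{\circ\}$ is $\mu+\delta_\circ$.
\medskip

Let $T_1,T_2$ be commuting doubly substochastic operators with kernels
$K_1,K_2$. Let $E_{12}$ be the space
$\hat\Omega\times[0,1]\times\hat\Omega\times[0,1]\times\hat\Omega$ with
the finite measure
\[
\hat\mu(ds)\ dt\ \hat K_1(s,ds')\ dt'\ \hat K_2(s',ds'').
\]
Define $E_{21}$ in the same way, with the two kernels interchanged. The
next lemma is the counterpart of the lurking unitary of \cite{AM}.

\begin{lemma}\label{lemlurk}
There is a measure preserving isomorphism $U:E_{12}\to E_{21}$, defined
modulo null sets, that leaves the end points $s$ and $s''$ unchanged.
\end{lemma}

\bp
We first check that
$\hat K_1\hat K_2(s,\cdot)=\hat K_2\hat K_1(s,\cdot)$ for
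$\hat\mu$-a.e.\ $s$. This is clear for $s=\dagger$. For a.e.\
$s\in\Omega$, both sides are probability measures on
$\Omega\cup\{\dagger\}$, and they agree on $\Omega$ because
$T_1T_2=T_2T_1$. Finally, $\hat K_1\hat K_2(\circ,\cdot)$ has mass $1$
at $\circ$. Its restriction to $\Omega$ is
\[
(\mu-\mu K_2)+(\mu-\mu K_1)K_2=\mu-\mu K_1K_2,
\]
and its mass at $\dagger$ is
\[
\int(1-T_21)\,d(\mu-\mu K_1)=\int (I-T_1)(I-T_2)1\,d\mu .
\]
Each of these is symmetric in the two indices.

So $(s,s'')$ has the same distribution $\nu$ in $E_{12}$ as in $E_{21}$.
The conditional measures given $(s,s'')$ have no atoms, because of the
variable $t$. A theorem of Rokhlin \cite{Ro} says that a standard finite
measure space whose conditional measures over a factor have no atoms is
isomorphic, over that factor, to the product of the factor with $[0,1]$.
Both spaces are therefore isomorphic over $(\hat\Omega^2,\nu)$ to the
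same product.
\ep

\begin{theorem}\label{thmpos}
Two commuting doubly substochastic operators on $L^p(\mu)$ have a
dilation on an $L^p$ space, in which $U_1$ and $U_2$ are induced by
commuting invertible measure preserving maps. In particular, they
satisfy (\ref{ando}).
\end{theorem}

\bp
(Step 1.) Let $\Gamma$ be the set of sequences $(s_i,t_i)_{i\in\Z}$ in
$\hat\Omega\times[0,1]$ such that some $s_i$ is in $\Omega$, the indices
with $s_i=\circ$ form an initial segment, and the indices with
$s_i=\dagger$ form a final segment. Either segment may be empty. For
$k\leq l$, let
\[
A_{kl}=\{s_k\neq\dagger,\ s_l\neq\circ\}.
\]
These sets increase to $\Gamma$ as $k\to-\infty$ and $l\to\infty$.

Let $L_i$ be $\hat K_1$ for even $i$, and $\hat K_2$ for odd $i$. Define
a $\sigma$-finite measure $\rho_{12}$ on $\Gamma$ by requiring that, on
$A_{kl}$, the variables $(s_k,t_k,\dots,t_{l-1},s_l)$ be distributed
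according to
\[
\hat\mu(ds_k)\prod_{i=k}^{l-1}dt_i\,L_i(s_i,ds_{i+1}).
\]
Property (a) makes this consistent when $l$ increases, and (b) does so
when $k$ decreases. So $\rho_{12}$ exists by Kolmogorov's theorem.
Define $\rho_{21}$ by interchanging the kernels. The shift $\sigma$,
given by $(\sigma\gamma)_i=\gamma_{i+1}$, carries each of these measures
to the other.

(Step 2.) Let $F$ be the map that applies $U$ to every block
\[
(s_{2i},t_{2i},s_{2i+1},t_{2i+1},s_{2i+2}).
\]
The sequence $(s_{2i})$ has the same distribution under $\rho_{12}$ and
$\rho_{21}$, since the extended kernels commute. Given this sequence,
the blocks are independent, and are distributed as in $E_{12}$ or
$E_{21}$ conditioned on the end points. So $F$ is an isomorphism from
$(\Gamma,\rho_{12})$ onto $(\Gamma,\rho_{21})$. It commutes with
$\sigma^2$. Therefore
\[
\tau_1=F^{-1}\sigma,\qquad \tau_2=\sigma F
\]
are automorphisms of $(\Gamma,\rho_{12})$, and
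$\tau_1\tau_2=\sigma^2=\tau_2\tau_1$.

(Step 3.) For $s\neq\circ$, let $\pi_s^{12}$ and $\pi_s^{21}$ be the two
laws of the future $(s_i,t_i)_{i\geq0}$ given $s_0=s$. Both $F$ and
$\sigma$ act on futures. For a.e.\ $s$, the map $F$ carries $\pi^{12}_s$
to $\pi^{21}_s$. The map $\sigma$ carries
\[
\pi^{12}_s\ \text{ to }\ \int \pi^{21}_{s'}\,\hat K_1(s,ds'),
\qquad\text{and}\qquad
\pi^{21}_s\ \text{ to }\ \int \pi^{12}_{s'}\,\hat K_2(s,ds').
\]
Hence $\tau_r$ carries $\pi_s^{12}$ to
$\int\pi^{12}_{s'}\hat K_r(s,ds')$. By induction, given
$s_0=s\in\Omega$, the law of $s_0\circ\tau_1^j\tau_2^k$ is
$\hat K_1^j\hat K_2^k(s,\cdot)$.

Let $Y=L^p(\rho_{12})$ and $U_rg=g\circ\tau_r$. Let $Jf$ be $f(s_0)$
where $s_0\in\Omega$, and $0$ elsewhere. On $\{s_0\in\Omega\}$ the
distribution of $s_0$ is $\mu$, so $J$ is an isometry. Let $Q$ be
restriction to this set, followed by conditional expectation given
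$s_0$. Then $QU_1^jU_2^kJ=T_1^jT_2^k$.
\ep

{\bf Remark.} The formulas for $\tau_1$ and $\tau_2$ are modelled on the
Berger--Coburn--Lebow form of a pair of isometries \cite{BCL}. Matching
the two kinds of path around a square is familiar from textile systems
\cite{Na} and rank two graphs \cite{KP}. The special case of two Markov
operators that preserve $\mu$ may well be folklore.

\section{Positive pairs with no dilation}\label{secneg}

Let $x_0,x_1,x_2$ be unit vectors in two dimensional $\ell^p$, with
non-negative entries, that satisfy
\begin{equation}\label{gram}
\la x_1,x_0^\sharp\ra=\la x_2,x_1^\sharp\ra .
\end{equation}
Write a vector in four dimensional $\ell^p$ as $\lambda e+x+\nu e'$,
where $e$ and $e'$ are the first and last basis vectors and $x$ occupies
the middle two coordinates. Define
\begin{equation}\label{pair}
\begin{aligned}
T_1(\lambda e+x+\nu e')&=\lambda x_1+\la x,x_1^\sharp\ra e',\\
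T_2(\lambda e+x+\nu e')&=\lambda x_2+\la x,x_0^\sharp\ra e'.
\end{aligned}
\end{equation}
These operators are positive, and by H\"older's inequality they are
contractions. Both $T_1T_2$ and $T_2T_1$ annihilate the last three basis
vectors, and (\ref{gram}) says that they agree on $e$. So $T_1$ and
$T_2$ commute.

When $p=2$, equation (\ref{gram}) says that $(x_0,x_1)$ and $(x_1,x_2)$
have the same Gram matrix, so an isometry takes one pair to the other.
For general $p$, a dilation would still produce this isometry. The proof
adapts an observation of S.~Parrott \cite{Pa}.

\begin{lemma}\label{lemiso}
If the pair (\ref{pair}) has a dilation on a strictly convex Banach
space, then
\begin{equation}\label{isom}
\|sx_0+tx_1\|=\|sx_1+tx_2\|\qquad\text{for all scalars } s,t .
\end{equation}
\end{lemma}

\bp
Since $QJ=I$, the map $J$ is an isometry.

Claim: If $\|T_rx\|=\|x\|$, then $U_rJx=JT_rx$.

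Indeed, both vectors have norm $\|x\|$. The contraction $Q$ sends their
midpoint to $T_rx$, so the midpoint has norm at least $\|x\|$. By strict
convexity the two vectors are equal.

The claim applies to each of the four equations
\[
T_1e=x_1,\qquad T_2e=x_2,\qquad T_1x_1=e',\qquad T_2x_0=e'.
\]
It gives
\[
U_2Jx_0=Je'=U_1Jx_1,\qquad U_2Jx_1=U_2U_1Je=U_1U_2Je=U_1Jx_2 .
\]
So $U_2J(sx_0+tx_1)=U_1J(sx_1+tx_2)$. Now take norms.
\ep

For the rest of the paper, $a$ and $b$ are the numbers in $(0,1)$
determined by
\[
a^p+b^p=1,\qquad b=a^{p-1}.
\]
They exist because $a^p+a^{p(p-1)}$ increases from $0$ to $2$ on
$[0,1]$. Put
\begin{equation}\label{delta}
\delta=a-b^{p-1}=a-a^{(p-1)^2}.
\end{equation}
Then $\delta=0$ only when $p=2$.

\begin{theorem}\label{thmneg}
Let $p\neq2$. The matrices
\[
T_1=\begin{pmatrix}0&0&0&0\\ a&0&0&0\\ b&0&0&0\\
0&a^{p-1}&b^{p-1}&0\end{pmatrix},
\qquad
T_2=\begin{pmatrix}0&0&0&0\\ 1&0&0&0\\ 0&0&0&0\\ 0&0&1&0\end{pmatrix}
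\]
are commuting positive contractions on four dimensional $\ell^p$. They
have no dilation on any strictly convex Banach space, and in particular
none on an $L^p$ space.
\end{theorem}

\bp
This is the pair (\ref{pair}) for
\[
x_0=(0,1),\qquad x_1=(a,b),\qquad x_2=(1,0),
\]
and (\ref{gram}) is the equation $b=a^{p-1}$. If there were a dilation,
then (\ref{isom}) with $t=1$ would give
\[
a^p+|s+b|^p=|sa+1|^p+|sb|^p\qquad(s\in\R).
\]
Differentiating at $s=0$ gives $b^{p-1}=a$, that is, $\delta=0$.
\ep

{\bf Remark 1.} The Gram matrix $\la x_i,x_j^\sharp\ra$ has two entries
off the diagonal. Commutativity matches one of them for the two pairs of
vectors, and $\delta$ is the mismatch in the other. The same asymmetry
underlies the positivity of the numerical index of real $L^p$
\cite{MMP}.

{\bf Remark 2.} Some restriction on $Y$ is needed, since commuting
contractions always have a dilation on some Banach space \cite{St}.

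\section{And\^o's inequality}\label{secineq}

All the polynomials in this section have real coefficients. A real
matrix has the same norm on real and on complex $\ell^p$, so we use real
scalars. We need three standard facts about $\ell^p$. First,
\begin{equation}\label{smooth}
\|x+ty\|^p=\|x\|^p+pt\la y,x^\sharp\ra+o(t)\qquad (t\to0),
\end{equation}
uniformly for $x$ and $y$ in bounded sets. Second, $x\mapsto x^\sharp$
is uniformly continuous on bounded sets, as a map into $\ell^q$. Third,
for each $r>0$ there is an $\omega>0$ such that
\begin{equation}\label{convex}
2\left\|\tfrac12(x+y)\right\|^p\leq\|x\|^p+\|y\|^p-\omega
\end{equation}
whenever $\|x\|,\|y\|\leq1$ and $\|x-y\|\geq r$.

\begin{theorem}\label{thmmat}
Let $p\neq2$. If $t$ is small and $t\delta<0$, the pair in
Theorem~\ref{thmneg} violates (\ref{ando}) for the polynomial
\[
P_t(z,w)=\begin{pmatrix}2^{-1/p}(w-tz)&0\\
\frac12z^2&2^{-1/q}(w+tz)\end{pmatrix}.
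\]
\end{theorem}

\bp
For any commuting pair $R_1,R_2$, the $p$-th power of the norm of
$P_t(R_1,R_2)$ is the supremum of
\[
\Phi_t(f,g)=\|(R_2-tR_1)f\|^p
+2\left\|\tfrac12\left(R_1^2f+(R_2+tR_1)g\right)\right\|^p
\]
subject to $2\|f\|^p+\|g\|^p=1$.

For the pair $T_1,T_2$, we have $2\|e\|^p+\|x_0\|^p=3$ and
\[
\Phi_t(e,x_0)=|1-ta|^p+|tb|^p+2\left|1+\tfrac12 t\,b^{p-1}\right|^p
=3-pt\delta+o(t).
\]
So $\|P_t(T_1,T_2)\|^p\geq1-pt\delta/3+o(t)$.

For the shifts, let $y=\frac12(S_1^2f+S_2g)$. By (\ref{smooth}),
$\Phi_t=\Phi_0+pt\Lambda+o(t)$ uniformly, where
\[
\Lambda(f,g)=\la S_1g,y^\sharp\ra-\la S_1f,(S_2f)^\sharp\ra .
\]
If $S_2g=S_1^2f$, then the first term is
$\la S_1^3S_2^{-1}f,(S_1^2f)^\sharp\ra$. By translation invariance this
equals the second term, so $\Lambda=0$. By uniform continuity, for each
$\eta>0$ there is an $r>0$ such that $|\Lambda|<\eta$ whenever
$\|S_1^2f-S_2g\|<r$.

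By convexity we always have $\Phi_0\leq1$. By (\ref{convex}),
$\Phi_0\leq1-\omega$ whenever $\|S_1^2f-S_2g\|\geq r$. Thus
$\sup\Phi_t\leq1+p\eta|t|+o(t)$ for every $\eta$, and so
$\|P_t(S_1,S_2)\|^p\leq1+o(t)$.
\ep

To get a scalar counterexample, we perturb an inequality that is sharp
at $p=2$. Let $p=2+\vare$ with $\vare>0$, and for $\xi\in\R^3$ define
\[
G_p(\xi_0,\xi_1,\xi_2)=\sqrt3\,(\xi_1\xi_0^\sharp+\xi_2\xi_1^\sharp)
-\xi_2\xi_0^\sharp
-\tfrac12\left(|\xi_0|^p+3|\xi_1|^p+|\xi_2|^p\right).
\]
Then
\[
G_2=-\tfrac12(\xi_0-\sqrt3\,\xi_1+\xi_2)^2 .
\]
Moreover, $G_p=G_2+\vare G'+O(\vare^2)$ uniformly on bounded sets, where
$G'$ is continuous. On the plane $\xi_0+\xi_2=\sqrt3\,\xi_1$,
differentiation in $p$ gives
\begin{equation}\label{Gprime}
G'=\tfrac12\xi_0^2\log|\xi_0|-\tfrac12\xi_2^2\log|\xi_2|
+\tfrac{\sqrt3}2\,\xi_1(\xi_2-\xi_0)\log|\xi_1| ,
\end{equation}
with $0\log0=0$.

\begin{lemma}\label{lemshift}
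For all sufficiently small $\vare>0$ and all real $f\in\ell^p(\Z)$,
\[
\sum_k\left(2\sqrt3\,f_{k+1}-f_{k+2}\right)f_k^\sharp\ \leq\
\left(\frac52+\frac\vare{20}\right)\|f\|_p^p .
\]
\end{lemma}

\bp
For $\xi=(\xi_0,\dots,\xi_7)$, put
\[
W_p(\xi)=\sum_{j=0}^5G_p(\xi_j,\xi_{j+1},\xi_{j+2}),\qquad
N_p(\xi)=\frac12\sum_{j=0}^5\left(|\xi_j|^p+|\xi_{j+2}|^p\right),
\]
and let $W'$ be the corresponding sum of values of $G'$. It suffices to
prove that
\begin{equation}\label{window}
W_p\leq\frac\vare{20}N_p\qquad\text{on }\R^8 .
\end{equation}
Indeed, applying this to $(f_k,\dots,f_{k+7})$ and summing over $k$
gives six times the inequality of the lemma. By homogeneity we may work
on the compact set $\{N_2=1\}$.

On this set $W_2\leq0$. Equality holds exactly at the points
\[
\xi_j=3^{-1/2}\cos\theta_j,\qquad \theta_j=\theta+j\pi/6 .
\]
At such a point $\xi_{j+6}=-\xi_j$, so the first two terms of
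(\ref{Gprime}) cancel in the sum. Also
$\xi_{j+1}-\xi_{j-1}=-3^{-1/2}\sin\theta_j$ and
$\sum_{j=1}^6\sin2\theta_j=0$. Hence
\[
W'=-\frac{\sqrt3}{12}\sum_{j=1}^6\sin2\theta_j\,\log|\cos\theta_j| .
\]
From the expansion
\[
\log|\cos\theta|=-\log2+\sum_{k\geq1}\frac{(-1)^{k+1}}k\cos2k\theta
\]
we see that $\sin2\theta\log|\cos\theta|$ is a series in $\sin2n\theta$,
whose $n$-th coefficient is $(-1)^n/(n^2-1)$ for $n\geq2$. Summing over
the six angles leaves only the multiples of $6$. Therefore
\[
|W'|\leq\frac{\sqrt3}2\sum_{n\geq1}\frac1{36n^2-1}
\leq\frac{\sqrt3}2\cdot\frac{\pi^2}{210}<0.041 .
\]

So $W'<0.045$ on a neighborhood of the zero set of $W_2$, and there
$W_p\leq0.045\,\vare+O(\vare^2)$. Off this neighborhood $W_2$ is bounded
above by a negative constant, so $W_p<0$ for small $\vare$. Since
$N_p\to1$ uniformly as $\vare\to0$, inequality (\ref{window}) follows.
\ep

\begin{theorem}\label{thmscal}
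For every $p\neq2$ sufficiently close to $2$, there are commuting
positive contractions on four dimensional $\ell^p$ that violate
(\ref{ando}) for the scalar polynomial
\[
P_t(z,w)=z^2+t\,(2\sqrt3\,zw-w^2),
\]
for all sufficiently small $t>0$.
\end{theorem}

\bp
Taking transposes interchanges $p$ and $q$ and changes neither side of
(\ref{ando}). So we may assume that $p=2+\vare$ with $\vare>0$. Let
\[
x(\psi)=\left((\cos\psi)^{2/p},(\sin\psi)^{2/p}\right),
\]
and take $x_0=x(\psi)$, $x_1=x(\pi/3)$ and $x_2=(0,1)$. At $p=2$,
equation (\ref{gram}) reads $\cos(\psi-\pi/3)=\sqrt3/2$, which has the
simple root $\pi/6$. By the implicit function theorem, (\ref{gram})
holds for some $\psi=\pi/6+O(\vare)$.

Define $T_1,T_2$ by (\ref{pair}). Let $\beta$ be the common value in
(\ref{gram}), and let $\gamma=\la x_2,x_0^\sharp\ra$. Then
\begin{equation}\label{lower}
P_t(T_1,T_2)e=\left(1+t\,(2\sqrt3\,\beta-\gamma)\right)e' .
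\end{equation}

The number $2\sqrt3\,\beta-\gamma-5/2$ is the sum of the values of $G_p$
at two triples, formed by the first coordinates and by the second
coordinates of $x_0,x_1,x_2$. These triples are within $O(\vare)$ of
\[
\left(\tfrac{\sqrt3}2,\tfrac12,0\right)\qquad\text{and}\qquad
\left(\tfrac12,\tfrac{\sqrt3}2,1\right),
\]
which both lie on the plane where $G_2=0$. So $G_2$ contributes
$O(\vare^2)$. By (\ref{Gprime}), the values of $G'$ at these two points
are $\frac3{16}\log3$ and $\frac3{16}\log3-\frac12\log2$, whose sum
exceeds $0.065$. Hence, for small $\vare$,
\begin{equation}\label{gain}
2\sqrt3\,\beta-\gamma>\frac52+0.06\,\vare .
\end{equation}

Fix such an $\vare$, small enough for Lemma~\ref{lemshift}. The operator
$S_1^{-1}S_2$ acts as a bilateral shift on each antidiagonal of $\Z^2$.
So $\|P_t(S_1,S_2)\|$ is the norm of $I+tR$ on $\ell^p(\Z)$, where
$(Rf)_k=2\sqrt3\,f_{k+1}-f_{k+2}$. By (\ref{smooth}) and
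Lemma~\ref{lemshift},
\[
\|P_t(S_1,S_2)\|\leq1+t\left(\frac52+0.05\,\vare\right)+o(t)
\qquad(t\searrow0).
\]
Comparing this with (\ref{lower}) and (\ref{gain}) finishes the proof.
\ep

\section{Hankel operators}

In Hilbert space, the transfer function of a lurking unitary is inner.
In the simplest case the transfer function is a column $\Psi(z)=u+zv$,
and the orthogonality of $u$ and $v$ makes $\la\Psi(1/z),\Psi(z)\ra$
constant, by removing the coefficients of both $z$ and $1/z$. In
$\ell^p$ these two coefficients are different, and we can remove one
while keeping the other.

With $a,b,\delta$ as in Section~\ref{secneg}, let
\[
u=(a,1),\qquad v=(1,-b),\qquad
\Psi(z)=u+zv,\qquad \Psi^\sharp(z)=u^\sharp+zv^\sharp .
\]
Then
\[
\|u\|_p^p+\|v\|_p^p=3,\qquad
\la v,u^\sharp\ra=a^{p-1}-b=0,\qquad
\la u,v^\sharp\ra=a-b^{p-1}=\delta .
\]
Therefore
\begin{equation}\label{half}
\la\Psi(1/z),\Psi^\sharp(z)\ra=3+\delta z .
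\end{equation}
Scalar functions with a one-sided orthogonality of this kind are studied
in \cite{CMR} under the name of $p$-inner functions. We now take
products, much as J.~Ortega-Cerd\`a and K.~Seip \cite{OS} did to bound
the constant in Nehari's theorem on the polydisk from below.

\begin{lemma}\label{lemriesz}
Let $\omega_0,\dots,\omega_{N-1}$ be unimodular, and write
\[
\prod_{l=0}^{N-1}\left(1+\frac\delta3\,\omega_lz^{2^l}\right)
=\sum_{k=0}^{2^N-1}\varphi_kz^k .
\]
Then $\left|\sum_k m_k\varphi_k\right|\leq\|m\|_{M_p}$ for every $m$ in
$M_p$.
\end{lemma}

\bp
Define polynomials with coefficients in $(\C^2)^{\otimes N}=\C^{2^N}$ by
\[
F(z)=\bigotimes_{l=0}^{N-1}\Psi(\overline{\omega_l}\,z^{2^l})
=\sum_jF_jz^j,\qquad
G(z)=\bigotimes_{l=0}^{N-1}\Psi^\sharp(\omega_lz^{2^l})=\sum_jG_jz^j .
\]
Binary expansions are unique. So, up to unimodular factors, the vectors
$F_j$ are the $2^N$ tensor products of $u$'s and $v$'s, each occurring
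once. The same holds for the $G_j$, with $u^\sharp$ and $v^\sharp$.
Hence
\[
\sum_j\|F_j\|_p^p=3^N=\sum_j\|G_j\|_q^q .
\]
By (\ref{half}), $\la F(1/z),G(z)\ra=3^N\sum_k\varphi_kz^k$. In other
words,
\[
\sum_j\la F_j,G_{j+k}\ra=3^N\varphi_k\qquad(k\in\Z),
\]
where $\varphi_k=0$ outside the range $0\leq k<2^N$.

Convolution by $m$ acts on each of the $2^N$ coordinates separately, so
its norm on vector-valued $\ell^p$ is still $\|m\|_{M_p}$. H\"older's
inequality now gives
\[
3^N\Big|\sum_km_k\varphi_k\Big|
=\Big|\sum_n\la(m*F)_n,G_n\ra\Big|
\leq\|m\|_{M_p}\,3^{N/p}\,3^{N/q}.
\]
\ep

\begin{theorem}\label{thmneh}
Let $p\neq2$. Given a sequence $c=(c_l)_{l\geq0}$, let $h_{2^l}=c_l$,
and let $h_k=0$ if $k$ is not a power of $2$.

\noindent
(i) The matrix $H(h)$ is bounded on $\ell^p$ if and only if
$c\in\ell^{\min(p,q)}$. In this case it is compact, and
$\|H(h)\|\leq\|c\|_p+\|c\|_q$.

\noindent
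(ii) The matrix $H(h)$ has a symbol in $M_p$ if and only if
$c\in\ell^1$. Every symbol $m$ in $M_p$ satisfies
\[
\|m\|_{M_p}\geq\frac{|\delta|}3\sum_l|c_l| .
\]
In particular, there are bounded Hankel operators on $\ell^p$ that have
no symbol in $M_p$.
\end{theorem}

\bp
(i) The first column and the first row show that $c$ must be in $\ell^p$
and in $\ell^q$.

Conversely, let $L$ be the part of $H(h)$ on and below the diagonal. A
non-zero entry in row $i$ of $L$ requires $i+1\leq2^l\leq2i+1$, and just
one $l$ satisfies this. So each row of $L$ has at most one non-zero
entry. Each column contains each $c_l$ at most once. Therefore
\[
\|Lx\|_p^p=\sum_{i,j}|L_{ij}|^p|x_j|^p\leq\|c\|_p^p\,\|x\|_p^p .
\]
The transpose of $H(h)-L$ has the same two properties. Its norm on
$\ell^q$, which is the norm of $H(h)-L$ on $\ell^p$, is therefore at
most $\|c\|_q$. Applying the resulting bound to the tails of $c$ shows
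that $H(h)$ is a norm limit of operators of finite rank.

(ii) If $c\in\ell^1$, then $h$, extended by zero, is a symbol in $M_p$.

Conversely, let $m\in M_p$ be a symbol. In Lemma~\ref{lemriesz} we have
$\varphi_0=1$, $\varphi_{2^l}=\delta\omega_l/3$, and $\varphi_k=0$ for
$k<0$. So the unknown coefficients $m_k$ with $k<0$ play no part, and
\[
\Big|m_0+\frac\delta3\sum_{l=0}^{N-1}\omega_lc_l\Big|\leq\|m\|_{M_p}.
\]
Choose the $\omega_l$ so that all the terms have the same argument, and
let $N$ tend to infinity. Since $\delta\neq0$, this proves (ii).
\ep

{\bf Remark 1.} A Hankel matrix intertwines the forward and backward
shifts on one-sided $\ell^p$. A symbol in $M_p$ is the same thing as a
bounded lifting that commutes with the bilateral shift. So commutant
lifting fails on $\ell^p$, even for a positive compact intertwining
operator, and even if any finite increase in norm is allowed.

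{\bf Remark 2.} Let $C_p(n)$ be the least constant such that $H(h)$ has
a symbol of norm at most $C_p(n)\|H(h)\|$ whenever $h$ is supported in
$[1,n]$. Nehari's theorem says that $C_2(n)=1$. Taking $c_l=1$ for
$2^l\leq n$, and $c_l=0$ otherwise, Theorem~\ref{thmneh} gives
\begin{equation}\label{growth}
C_p(n)\ \geq\ \frac{|\delta|}6\,(\log_2n)^{1/\max(p,q)} .
\end{equation}

\begin{question}
What is the true order of growth of $C_p(n)$?
\end{question}

Our counterexamples to And\^o's theorem use the fact that $J$ and $Q$
are contractions, and the scalar one requires $p$ to be near $2$.

\begin{question}
Does the scalar case of (\ref{ando}) fail for commuting positive
contractions for every $p\neq2$? Does it hold if the right-hand side is
multiplied by a constant depending on $p$?
\end{question}

\end{document}
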